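\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\DeclareMathOperator{\Int}{int}
\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbf{R}}
\title[Branched coverings of bounded degree]
{Epimorphisms onto free groups and \\ branched coverings of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 57M12; Secondary: 57Q15, 57Q65, 57M05}
\keywords{branched covering, degree, free group, handlebody, splitting homomorphism}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{abstract} This paper shows that every closed, oriented, smooth $n$-manifold is a
piecewise linear branched covering of $S^n$ with degree bounded in terms of $n$ alone.
Such a bound was known for $n\leq 4$. The result is the rank zero case of a realization
theorem: every epimorphism from the fundamental group onto a free group of rank $k$ is
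induced by a branched covering of the connected sum of $k$ copies of
$S^1\times S^{n-1}$, with the same bound on the degree.
\end{abstract}

\maketitle

\section{Introduction}

Alexander \cite{Al} proved in 1920 that every closed, oriented, piecewise linear (PL)
$n$-manifold is a branched covering of $S^n$. The degree of his covering grows with the
number of simplices in a triangulation. It is an old problem whether the degree can be
bounded in terms of $n$. Berstein and Edmonds \cite{Be-Ed} showed that the $n$-torus
requires degree at least $n$. In low dimensions this degree suffices for all manifolds.
That is classical for surfaces, and the next two cases are due to Hilden \cite{Hil},
Hirsch \cite{Hir}, and Montesinos \cite{Mo}, and to Piergallini \cite{Pi}.

\begin{thm}[Hilden-Hirsch-Montesinos, Piergallini] For $n=3$ and $n=4$ every closed,
oriented PL $n$-manifold is an $n$-fold branched covering of $S^n$.
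\hfill \qedsymbol \end{thm}

To our knowledge no bound depending only on $n$ has been obtained for any $n\geq 5$.
We give one in every dimension.

\begin{thm} For each $n\geq 4$ there is an integer $d(n)$ such that every closed,
oriented, smooth $n$-manifold is a $d(n)$-fold PL branched covering of $S^n$. \end{thm}

Our proof loosely resembles the method of splitting homomorphisms, which Stallings \cite{St2}
and Jaco \cite{Ja} applied to the Poincar\'{e} Conjecture and Myers \cite{My} to the
Geometrization Conjecture. That method has two parts. First, an epimorphism from a surface group
onto a free group is realized by a map into a handlebody. Second, an inefficient Heegaard
splitting is simplified by cutting along a sphere. Here we realize an epimorphism onto a free group by a map into an
$n$-dimensional handlebody, and then improve the map by cutting along the boundary of a
ball or handlebody.

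The proof yields more than Theorem 1.2. Let $F_k$ be the free group of rank $k$, and let
$N_k$ be the connected sum of $k$ copies of $S^1\times S^{n-1}$. Thus $\pi_1(N_k)=F_k$,
and $N_0=S^n$.

\begin{thm} For each $n\geq 4$ there is an integer $d(n)$ with the following property.
Let $M$ be a closed, oriented, smooth $n$-manifold, let $k\geq 0$, and let
$\varphi:\pi_1(M)\rightarrow F_k$ be an epimorphism. Then for every $d\geq d(n)$ there is
a $d$-fold PL branched covering $M\rightarrow N_k$ which induces $\varphi$. \end{thm}

A geometric property is thereby shown to be equivalent to an algebraic one.

\begin{cor} For a closed, oriented, smooth manifold $M$ of dimension $n\geq 4$ the
following are equivalent.
\begin{enumerate}
\item $\pi_1(M)$ maps onto $F_k$.
\item $M$ is a $d(n)$-fold PL branched covering of $N_k$.
\item There is a map $M\rightarrow N_k$ of non-zero degree.
\end{enumerate} \end{cor}

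The closest earlier results are again in low dimensions. Edmonds \cite{Ed} showed that a
$\pi_1$-surjective map of degree at least three between closed, oriented 3-manifolds is
homotopic to a branched covering. Piergallini and Zuddas \cite{Pi-Zu} characterized the
4-manifolds which are branched coverings of $N_k$, with a small explicit degree.

Two further ideas in the proof have precedents. Gromov \cite{Gr} observed that closed
$n$-manifolds admit maps to $\R^n$ whose multiplicity is bounded in terms of $n$.
Proposition 3.1 is a version of this which counts simplices, and we prove it directly.
The joining of separate pieces along arcs in Section 4 is modelled on the binding ties of
Stallings \cite{St1}. Our value of $d(n)$ is very large, and we do not decide whether
$n$ sheets always suffice.

Section 2 collects definitions and three preliminary lemmas. Section 3 realizes $\varphi$
by a map which reverses orientation only on a bounded number of ``layers'' of balls.
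Section 4 shows that a layer can be removed by adding two sheets, however many balls it
contains. Section 5 proves the results stated above, and Section 6 comments on the bound.

Manifolds denoted by $M$ are connected, and $n\geq 4$ throughout. A smooth manifold
carries the PL structure given by its smooth triangulations. Maps, balls, and
homeomorphisms are PL unless described otherwise. Induced homomorphisms are considered up
to conjugation. We use general position, regular neighborhoods, the disk theorem, and the
Alexander trick as presented in \cite{Ro-Sa} and \cite{Hu}.

\section{Branched coverings and handlebodies}

Let $f$ be a map between oriented $n$-manifolds. We call $f$ \textit{positive} on a compact
$n$-dimensional submanifold $X$ if $X$ has a triangulation such that $f$ restricts to an
orientation preserving embedding on each $n$-simplex. Two $n$-simplices of $X$ with a
common facet are then sent to opposite sides of the image of that facet. Hence $f|_X$ is
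locally injective off the $(n-2)$-skeleton.

A \textit{branched covering} is a map $M\rightarrow N$ of closed, oriented $n$-manifolds
which is positive on all of $M$. It is finite to one, and it is an ordinary covering over
the complement of a subpolyhedron of codimension two. The number of sheets equals the
homological degree.

The \textit{valence} of a triangulation of an $n$-manifold is the largest number of
$n$-simplices which contain a common vertex.

\begin{lem}[Whitney] There is an integer $c=c(n)$ such that every closed, smooth
$n$-manifold has smooth triangulations of arbitrarily small mesh and valence at most $c$.
\end{lem}

\begin{proof} The triangulations constructed in \cite[Chapter IV]{Wh} have this property;
see also \cite{BKW}. One embeds the manifold in $\R^{2n+1}$ and intersects it with a small
perturbation of the barycentric subdivision of a sufficiently fine cubical lattice. The
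resulting triangulation is isomorphic to a subcomplex of the second barycentric
subdivision of the lattice, so its valence is bounded in terms of $n$. \end{proof}

A \textit{rose} is a wedge of $k$ circles; for $k=0$ it is a point. Let $\Sigma_k$ be a
regular neighborhood of a rose in $\R^{n-1}$, and let
$V_k=\Sigma_k\times[-1,1]\subset\R^n$. The double of the handlebody $V_k$ is $N_k$. We
regard $V_k$ as a submanifold of $N_k$ and identify the fundamental groups of $\Sigma_k$,
$V_k$, and $N_k$ with $F_k$. A \textit{core} of $N_k$ is an embedding of the rose in $N_k$
which is homotopic to the given embedding in $\Sigma_k\times\{0\}$. For $X\subset N_k$ we
write $X^*$ for the closure of $N_k-X$.

\begin{lem} If $C$ is a regular neighborhood of a core of $N_k$, then there is a
homeomorphism $C^*\rightarrow C$ which is the identity on $\bd C$. \end{lem}

\begin{proof} In a manifold of dimension at least four, homotopic embeddings of a graph
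are ambient isotopic. By the uniqueness of regular neighborhoods some homeomorphism of
$N_k$ carries $C$ onto $V_k$. For $V_k$ we use the reflection of the double. \end{proof}

The next lemma supplies the sheets which will be added to a map.

\begin{lem} Let $H\subset N_k$ be a submanifold with a product structure
$H\cong\Sigma\times[-1,1]$, where $\Sigma$ is a compact, connected $(n-1)$-manifold with
non-empty boundary. Let $\iota(x,s)=(x,-s)$ be the reflection of $H$. Then there are an
oriented $n$-manifold $Z$ and a positive map $\pi:Z\rightarrow N_k$ such that
\begin{enumerate}
\item $\pi$ maps $\bd Z$ homeomorphically onto $\bd H$ and maps a collar of $\bd Z$ into
$H$,
\item a generic point of $H$ has two preimages, and a generic point of $H^*$ has one, and
\item there is a homeomorphism $\alpha:Z\rightarrow H^*$ which equals $\iota\circ\pi$ on
$\bd Z$.
\end{enumerate} \end{lem}

\begin{proof} Let $\bd_+H=(\Sigma\times\{1\})\cup(\bd\Sigma\times[0,1])$. By absorbing a
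collar we get a homeomorphism $e:\bd_+H\times[0,1]\rightarrow\Sigma\times[0,1]$ such that
$e(x,1)=x$. It carries the rest of the boundary of $\bd_+H\times[0,1]$ onto
$\Sigma\times\{0\}$. Extend it to $e:\bd H\times[0,1]\rightarrow H$ by the rule
$e(\iota x,t)=\iota e(x,t)$. Then $e(\iota x,0)=e(x,0)$, and $e$ embeds
$\bd H\times(0,1]$ as a dense subset of $H$.

Define $\pi:\bd H\times[-1,1]\rightarrow H$ by
\[ \pi(x,t)=e(x,t) \ \text{ for } t\geq 0, \qquad
\pi(x,t)=e(\iota x,-t) \ \text{ for } t\leq 0. \]
The involution $(x,t)\mapsto(\iota x,-t)$ preserves orientation, so $\pi$ is positive for
a suitable orientation of its domain. It is generically two to one, and we have
$\pi(x,1)=x$ and $\pi(x,-1)=\iota x$.

Form $Z$ by attaching $H^*$ along $\bd H\times\{1\}$, and let $\pi$ be the inclusion on
$H^*$. The two parts of $Z$ are sent to opposite sides of $\bd H$, so their orientations
are compatible. This gives (1) and (2). Since $Z$ is $H^*$ with an external collar, there
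is a homeomorphism $\alpha:Z\rightarrow H^*$ with $\alpha(x,-1)=x$. This gives (3).
\end{proof}

\section{Realizing an epimorphism with few layers}

In this section $M$ and $\varphi$ are as in Theorem 1.3. With $c$ as in Lemma 2.1, put
\[ a=c(n-1)^2, \qquad m=2^{n-1}(3^{n-1}a+n)(3n)^n. \]
Suppose a map to $\R^n$ embeds an oriented $n$-simplex linearly. The simplex is called
\textit{positive} or \textit{negative} according as the map preserves or reverses its
orientation. Simplices are closed.

\begin{prop} There are a triangulation of $M$ and a map $f:M\rightarrow\Int V_k$ inducing
$\varphi$ such that $f$ embeds each $n$-simplex linearly, and each point of $\R^n$ lies in
the images of at most $m$ negative simplices. \end{prop}

\begin{proof} We first map $M$ to $\Sigma_k$, so that the fibers are graphs. We then add a
last coordinate which increases along almost all of each fiber and which places distinct
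circles of a fiber at generic heights.

\smallskip
\textit{Step 1: the first $n-1$ coordinates.} Since $\Sigma_k$ is aspherical, $\varphi$ is
induced by a continuous map $M\rightarrow\Int\Sigma_k$. Choose a fine triangulation $K$ of
$M$ of valence at most $c$. Approximate the map by a homotopic map
$g:M\rightarrow\Int\Sigma_k$ which is linear on the simplices of $K$. We may assume that
the coordinates of the images of the vertices are algebraically independent over
$\mathbf{Q}$.

Then $g$ embeds each $(n-1)$-simplex. Also, the images of any $n$ pairwise disjoint
$(n-2)$-simplices lie in $n$ hyperplanes of $\R^{n-1}$ which have no common point. Choose a
cubical grid $Q$ in $\R^{n-1}$ so fine that none of its cells meets all of these images,
for any such collection of $n$ simplices. A \textit{cube} will mean an $(n-1)$-dimensional
cell of $Q$.

Let $q$ be a cell of $Q$, of any dimension, and let $\tau$ be an $n$-simplex of $K$ whose
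image meets $q$. Call $\tau$ \textit{clean over $q$} if the images of all its
$(n-2)$-faces miss $q$, and \textit{singular over $q$} otherwise.

At most $a$ simplices are singular over $q$. Indeed, take a maximal pairwise disjoint
family of $(n-2)$-simplices whose images meet $q$. It has at most $n-1$ members, each with
$n-1$ vertices, and every singular simplex contains one of these vertices.

\smallskip
\textit{Step 2: the graphs $G(q)$.} Suppose $\tau$ is clean over $q$. The frontier of the
image of $\tau$, or of a facet of $\tau$, is contained in the images of $(n-2)$-faces. So
$q$ lies in the interior of $g(\tau)$, and for each facet it lies either in the interior of
the image or outside the image. Choose an affine function $t$ on $\tau$ such that $(g,t)$
is an orientation preserving coordinate system. Then $\tau\cap g^{-1}(q)$ is a prism over
$q$. Its bottom, with respect to $t$, lies in one facet $\tau_-$, and its top lies in
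another facet $\tau_+$.

Let $G(q)$ be the directed graph which has an edge from $\tau_-$ to $\tau_+$ for each
$\tau$ clean over $q$. We identify this edge with $\tau$. Whether a facet is a top or a
bottom is determined by the sign of $g$ on it, relative to the boundary orientation. The
two $n$-simplices containing a facet induce opposite orientations on it. Hence at most one
edge enters each vertex of $G(q)$, and at most one leaves. The components of $G(q)$ are
therefore directed paths and directed cycles.

If $q'$ is a face of $q$, then $G(q)$ is a subgraph of $G(q')$. In particular each cycle
of $G(q)$ is a component of $G(q')$.

Fix a total order on the $n$-simplices of $K$. The least edge of a cycle of $G(q)$ will be
called its \textit{seam}.

\smallskip
\textit{Step 3: the last coordinate.} The non-empty polytopes $\sigma\cap g^{-1}(q)$, for
$\sigma\in K$ and $q\in Q$, form a cell complex subdividing $K$. Let $K'$ be a derived
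subdivision of this complex. When $\sigma$ is a vertex or an edge of $G(q)$, we choose the
new vertex $v(\sigma,q)$ of the polytope $\sigma\cap g^{-1}(q)$ to lie over the center of
$q$.

We define functions $\eta$ and $\theta$ on $M$ which are linear on the simplices of $K'$.
Choose algebraically independent real numbers $\eta(q,Y)$, one for each cell $q$ of $Q$ and
each cycle $Y$ of $G(q)$. Let $\eta$ take the value $\eta(q,Y)$ at $v(\sigma,q)$ whenever
$\sigma$ is a vertex or an edge of $Y$. Let it vanish at all other vertices of $K'$.

Deleting the seams from $G(q)$ leaves a union of directed paths. So we can choose the
values of $\theta$ in such a way that
\begin{equation}
\theta(v(\tau_-,q))<\theta(v(\tau,q))<\theta(v(\tau_+,q))
\end{equation}
for every $q$ and every edge $\tau$ of $G(q)$ which is not a seam. For $\epsilon\geq 0$ put
\[ f_\epsilon=(g,\eta+\epsilon\theta):M\rightarrow\R^{n-1}\times\R. \]

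Each $n$-simplex of $K'$ lies in a unique $n$-dimensional polytope $\tau\cap g^{-1}(q)$,
where $\tau$ is an $n$-simplex of $K$ and $q$ is a cube. Call this polytope \textit{good}
if $\tau$ is clean over $q$ and is not a seam in $G(q')$ for any face $q'$ of $q$,
including $q$ itself. Otherwise call it \textit{bad}. An $n$-simplex of $K'$ is good or bad
according to the polytope which contains it.

For $\epsilon>0$ every good simplex is positive for $f_\epsilon$. To see this, note that
the simplex corresponds to a complete flag of faces of the prism. So it has an edge on
which $g$ is constant, joining $v(\tau,q')$ to $v(\tau_\pm,q')$ for some face $q'$ of $q$.
Along this edge $\eta$ is constant, and by (1) $\theta$ increases with $t$. Thus the
partial derivative of $\eta+\epsilon\theta$ with respect to $t$ is positive on the simplex,
and so is the Jacobian of $f_\epsilon$.

\smallskip
\textit{Step 4: counting the bad simplices.} Fix a cube $q$. If $\tau\cap g^{-1}(q)$ is
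bad, then one of the following holds.
\begin{enumerate}
\item[(i)] $\tau$ is singular over $q$.
\item[(ii)] For some proper face $q'$ of $q$, $\tau$ is the seam of a cycle of $G(q')$
which is not a cycle of $G(q)$.
\item[(iii)] $\tau$ is the seam of a cycle of $G(q)$.
\end{enumerate}
A cycle as in (ii) has an edge which is singular over $q$. Distinct cycles of $G(q')$ have
no edges in common, so each $q'$ accounts for at most $a$ simplices of type (ii). Since $q$
has $3^{n-1}-1$ proper faces, at most $3^{n-1}a$ simplices are of type (i) or (ii).

The number of simplices of type (iii) is not bounded, and this is the reason for
introducing $\eta$. For a cycle $Y$ of $G(q)$ let $\eta_Y:q\rightarrow\R$ be linear on the
barycentric subdivision of $q$, with value $\eta(q',Y)$ at the center of each face $q'$. If
$\tau$ is the seam of $Y$, then $f_0$ maps $\tau\cap g^{-1}(q)$ onto the graph of $\eta_Y$.

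No $n+1$ of these graphs have a common point. For let $Y_0,\ldots,Y_n$ be distinct cycles,
and consider an $(n-1)$-simplex of the barycentric subdivision of $q$. It corresponds to a
flag of faces $q_1,\ldots,q_n$. By algebraic independence the $n\times n$ matrix with
entries
\[ \eta(q_i,Y_j)-\eta(q_i,Y_0), \qquad 1\leq i,j\leq n, \]
is non-singular. The barycentric coordinates of a point at which all the $\eta_{Y_j}$
agreed would give a linear relation among its rows.

A point of $\R^n$ lies over at most $2^{n-1}$ cubes. It therefore lies in the images under
$f_0$ of at most $2^{n-1}(3^{n-1}a+n)$ bad polytopes. Each of these has fewer than $3n$
facets, and so it has at most $(3n)^n$ complete flags of faces. Hence any $m+1$ bad
simplices have images under $f_0$ with empty intersection.

By compactness the last statement remains true for $f_\epsilon$ when $\epsilon>0$ is small.
Now perturb the images of the vertices of $K'$ slightly, so that every $n$-simplex is
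embedded. The statement still holds, and the good simplices remain positive. Finally,
rescale the last coordinate so that the image lies in $\Int V_k$. The resulting map $f$ is
homotopic in $V_k$ to $(g,0)$, so it induces $\varphi$. \end{proof}

We now put this map in a more convenient form. A \textit{layer} of a map
$f:M\rightarrow N_k$ is a non-empty finite collection of $n$-balls $B_i\subset M$ such that
$f$ restricts to an orientation reversing embedding on each $B_i$, and the images $f(B_i)$
are pairwise disjoint. We say that $f$ is \textit{$\ell$-layered} if there are $\ell$
layers such that all their balls are pairwise disjoint and $f$ is positive on the closure
of the complement of these balls. A $0$-layered map is a branched covering.

\begin{prop} The epimorphism $\varphi$ is induced by an $\ell$-layered map
$M\rightarrow N_k$ of degree zero, for some $\ell\leq 2^nm$. \end{prop}

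\begin{proof} Let $f$ be given by Proposition 3.1. By compactness there is a cubical grid in
$\R^n$ so fine that each of its $n$-cubes meets the images of at most $m$ negative
simplices. The preimages of these cubes cut the negative simplices into convex
$n$-dimensional polytopes, which we call \textit{pieces}.

Color the cubes with $2^n$ colors according to the parities of their coordinates. Distinct
cubes of the same color are disjoint. Number the pieces over each cube with distinct
integers between $1$ and $m$. Sorting the pieces by color and number gives at most $2^nm$
classes, and the pieces in any one class have disjoint images.

For each piece $A$ choose a convex polytope $D\subset\Int V_k$ which contains $f(A)$ in its
interior. Take these so small that within each class they are still disjoint. Choose also a
convex $n$-dimensional polytope $B\subset\Int A$. Keep $f$ unchanged on $\bd A$, and
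redefine it in the interior of $A$ so that it maps the shell $A-\Int B$ homeomorphically
onto the shell $D-\Int f(A)$, and maps $B$ homeomorphically onto $D$.

The shell is now sent to the other side of $f(\bd A)$, so the new map is positive on it.
The map is orientation reversing on $B$. The balls $B$ are pairwise disjoint, and those
from one class form a layer. We have changed $f$ only in the interiors of balls, so it
still induces $\varphi$. Its image lies in $V_k$, so its degree is zero. \end{proof}

\section{Removing a layer}

\begin{prop} Let $f:M\rightarrow N_k$ be an $\ell$-layered map, where $\ell\geq 1$, which
induces an epimorphism $\varphi$. Then $\varphi$ is induced by an $(\ell-1)$-layered map
of degree $\deg f+2$. \end{prop}

\begin{proof} Let $B_1,\ldots,B_r$ be one of the layers, and put $D_i=f(B_i)$. We join the
$B_i$ into a single handlebody $R$, remove $R$, and insert a copy of $R$ which is mapped
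positively.

\smallskip
\textit{Step 1: two graphs.} Let $M_0$ be the complement in $M$ of the interiors of all the
balls of all the layers. It is connected, and $\pi_1(M_0)\cong\pi_1(M)$. Since $f$ is
positive on $M_0$, the map $f|_{M_0}$ is locally injective off a subpolyhedron of
codimension two. Choose a generic point $t_i\in\bd B_i$ for each $i$. The map $f$ has
opposite signs on the two sides of $\bd B_i$, so it sends a neighborhood of $t_i$ in $M_0$
homeomorphically onto a neighborhood of $f(t_i)$ in $D_i$.

Since $\varphi$ is onto, there is a rose in $\Int M_0$ whose image under $f$ is homotopic to
a core of $N_k$. Join its vertex to each $t_i$ by an arc, obtaining a graph $T\subset M_0$
which meets $\bd M_0$ only in the $t_i$. By general position we may assume that $T$ is
embedded, that $f|_{M_0}$ is locally injective at every point of $T$, and that $f$ is
injective on $T$. Then $f$ embeds a neighborhood of $T$ in $M_0$. The graph $f(T)$ may pass
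through the $D_i$ many times; this will not matter.

The $D_i$ are disjoint balls. So we can choose a second embedded graph $T'\subset N_k$,
consisting of a core together with arcs from its vertex to the points $f(t_i)$, which meets
$\bigcup D_i$ only in these points. By general position we may assume that it also meets
$f(T)$ only in these points.

\smallskip
\textit{Step 2: their neighborhoods.} Take a fine triangulation in which $f$ is simplicial
and all these sets are subcomplexes. Let $U$ be the second derived neighborhood of $T$ in
$M_0$. Let $C'$ be the second derived neighborhood of $T'$ in $N_k-\bigcup\Int D_i$. Then
$f$ maps $U$ homeomorphically onto a handlebody $C$, and
\[ C\cap C'=\delta_1\cup\cdots\cup\delta_r, \]
where $\delta_i=f(U\cap B_i)=C'\cap D_i$ is an $(n-1)$-disk in $\bd D_i$. Near $\delta_i$
the handlebody $C$ lies inside $D_i$, and $C'$ lies outside. Put
\begin{gather*}
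R=U\cup\bigcup B_i, \qquad D=C'\cup\bigcup D_i, \qquad H=C\cup C', \\
P=\bd C-\bigcup\Int\delta_i, \qquad P'=\bd C'-\bigcup\Int\delta_i.
\end{gather*}
Thus $\bd H=P\cup P'$. Both $C$ and $D$ are regular neighborhoods of cores, so Lemma 2.2
applies to them. The handlebody $R$ misses the balls of the other layers.

The orientable manifold $H$ consists of two handlebodies glued along the disks $\delta_i$.
Each of the two handlebodies is the product of an $(n-1)$-dimensional handlebody with
$[-1,1]$. By the disk theorem we can choose these product structures so that each
$\delta_i$ is a subproduct on which they agree. Then $H\cong\Sigma\times[-1,1]$, and the
reflection $\iota$ of $H$ preserves $C$, $C'$, and each $\delta_i$. It therefore preserves
$P$ and $P'$.

\smallskip
\textit{Step 3: the new piece.} Let $\pi:Z\rightarrow N_k$ be given by Lemma 2.3 for $H$,
and identify $\bd Z$ with $\bd H$ by means of $\pi$. The set $P'$ lies in both $\bd Z$ and
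$\bd D^*$. Define
\[ R'=Z\cup_{P'}D^*, \]
and let $\psi:R'\rightarrow N_k$ equal $\pi$ on $Z$ and the inclusion on $D^*$. Near $P'$
the map $\psi$ sends $Z$ to the inside of $C'$ and $D^*$ to the outside. Hence the
orientations of $Z$ and $D^*$ are compatible, and $\psi$ is positive.

The boundary of $R'$ consists of $P$ and the $r$ disks $\bd D_i-\Int\delta_i$, joined along
the spheres $\bd\delta_i$. The boundary of $R$ consists of the corresponding subsets of
$\bd U$ and of the $\bd B_i$, joined in the same way. So there is a homeomorphism
$j:\bd R'\rightarrow\bd R$ with $f\circ j=\psi|_{\bd R'}$.

\smallskip
\textit{Step 4: $j$ extends to a homeomorphism $R'\rightarrow R$.} By Lemma 2.2 there is a
homeomorphism $D^*\rightarrow D$ which is the identity on $\bd D$. Since $D$ is $C'$ with
balls attached along the disks $\delta_i$, there is a homeomorphism $D\rightarrow C'$ which
is the identity on $P'$. Composing these with $\iota$ gives a homeomorphism
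$\beta:D^*\rightarrow C'$ which equals $\iota$ on $P'$.

The homeomorphism $\alpha:Z\rightarrow H^*$ of Lemma 2.3 equals $\iota$ on $P\cup P'$. So
$\alpha$ and $\beta$ fit together to give a homeomorphism
\[ R'\longrightarrow H^*\cup C'=C^* \]
which equals $\iota$ on $P$. Follow it by the homeomorphism $C^*\rightarrow C$ of Lemma 2.2
and then by $\iota:C\rightarrow C$. The result is a homeomorphism $R'\rightarrow C$ which is
the identity on $P$.

Next apply $(f|_U)^{-1}:C\rightarrow U$. Since $R$ is $U$ with balls attached along disks,
there is a homeomorphism $U\rightarrow R$ which is the identity on $j(P)$. Altogether we
obtain a homeomorphism $\gamma:R'\rightarrow R$ which agrees with $j$ on $P$. The rest of
$\bd R'$ consists of disjoint disks, so by the Alexander trick $\gamma|_{\bd R'}$ is
isotopic to $j$. After adjusting $\gamma$ in a collar we may assume that it extends $j$.

\smallskip
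\textit{Step 5: the new map.} Let $f'$ equal $f$ outside $R$ and $\psi\circ\gamma^{-1}$ on
$R$. Near the interior of $j(P)$ both $f$ and $f'$ send $R$ to the inside of $C$. As $f$ is
positive on $U$, it follows that $\gamma$ preserves orientation. Thus $f'$ is positive on
$R$. The other layers are unchanged, so $f'$ is $(\ell-1)$-layered.

Since $R$ is a regular neighborhood of a graph, $\pi_1(M-R)$ maps onto $\pi_1(M)$. Hence
$f'$ induces $\varphi$. Finally, consider a generic point in the interior of $C'$. It has no
preimage in $R$ under $f$. Under $\psi$ it has two preimages in $Z$ and none in $D^*$.
Therefore $\deg f'=\deg f+2$. \end{proof}

The same construction, without a layer, adds a single sheet.

\begin{lem} If an epimorphism $\varphi$ is induced by a $d$-fold branched covering
$p:M\rightarrow N_k$, then it is induced by a $(d+1)$-fold branched covering. \end{lem}

\begin{proof} As in Step 1, choose a rose in $M$ with a regular neighborhood $U$ which $p$
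maps homeomorphically onto a regular neighborhood $C$ of a core. Apply Lemma 2.3 with
$H=C$. The composition of $\alpha:Z\rightarrow C^*$, the homeomorphism $C^*\rightarrow C$ of
Lemma 2.2, the reflection $\iota$, and $(p|_U)^{-1}$ is a homeomorphism
$\gamma:Z\rightarrow U$. It satisfies $p\circ\gamma=\pi$ on $\bd Z$. Replace $p|_U$ by
$\pi\circ\gamma^{-1}$. As in Step 5 the new map is positive and induces $\varphi$. A generic
point of $C^*$ has gained one preimage. \end{proof}

\section{The main theorems}

\begin{proof}[Proof of Theorem 1.3] Put $d(n)=2^{n+1}m$. By Proposition 3.2, $\varphi$ is
induced by an $\ell$-layered map of degree zero with $\ell\leq 2^nm$. Apply Proposition 4.1
$\ell$ times. The result is a $0$-layered map, that is, a branched covering, which induces
$\varphi$ and has degree $2\ell\leq d(n)$. Lemma 4.2 then gives every larger degree.
\end{proof}

\begin{proof}[Proof of Theorem 1.2] Take $k=0$ in Theorem 1.3. \end{proof}

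\begin{proof}[Proof of Corollary 1.4] Theorem 1.3 shows that (1) implies (2), and clearly
(2) implies (3). A map as in (3) cannot lift to an infinite sheeted covering space of $N_k$,
so the image of $\pi_1(M)$ has finite index in $F_k$. This image is a free group of rank at
least $k$, and hence it maps onto $F_k$. \end{proof}

\section{Remarks on the bound}

The proof gives the value
\[ d(n)=4^n(3n)^n\left(3^{n-1}(n-1)^2c(n)+n\right), \]
which does not depend on $k$. It is far from the lower bound $n$ of \cite{Be-Ed}, and we
make no claim of sharpness. The branch sets which we obtain are polyhedra of codimension
two and need not be submanifolds.

Smoothness was used only in Lemma 2.1. Every PL manifold of dimension at most seven can be
smoothed, so in dimensions five, six, and seven the theorems hold for all closed, oriented
PL manifolds. When $k=0$ the mesh of $K$ plays no role. Thus any closed, oriented PL
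$n$-manifold with a triangulation of valence $c$ is a branched covering of $S^n$ whose
degree is given by the same formula, with $c$ in place of $c(n)$. For non-smoothable
manifolds we have not shown that the dependence on $c$ can be removed.

\end{document}
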